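\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\av}[1]{\{\!\!\{#1\}\!\!\}}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\MM}{\mathbb M}
\newcommand{\NN}{\mathbb N}

\title{A Split Form Scheme is BD Entropy Stable and Convergent for the Compressible Navier-Stokes Equations with Degenerate Viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a fully discrete scheme for the barotropic compressible Navier-Stokes equations with viscosity proportional to the density. These include the viscous shallow water equations and, with a Bohm term, the quantum Navier-Stokes equations. On uniform periodic grids in any dimension, and for every time step, the scheme has a solution with positive density, conserves mass, and dissipates both the energy and the Bresch-Desjardins (BD) entropy.

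The square root of the density is advected in split form. One part of the viscous stress is the exact commutator of this split form with the difference operator. The other part is a weighted curl that vanishes on the discrete logarithmic gradient of the density.

We prove that a subsequence of the numerical solutions converges to a global weak solution that satisfies both entropy inequalities. This holds for every adiabatic exponent $\gamma>1$ and all initial data with finite energy and BD entropy, vacuum included. No bound on the numerical solution is assumed.
\end{abstract}

\section{Introduction}

Bresch and Desjardins \cite{BD} discovered that the barotropic compressible Navier-Stokes equations (NSE) have a second entropy when the viscosity is proportional to the density. This is the viscosity law of the viscous shallow water equations and of the quantum NSE. It degenerates at vacuum, where the energy then gives no control of the velocity. In return, the BD entropy bounds the gradient of the square root of the density.

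The theory of large solutions is built on that bound. Mellet and Vasseur \cite{MV} proved that weak solutions are stable under weak limits. It took almost another decade to construct them, because it is hard to find approximations that keep all of the estimates. Existence is due to Vasseur and Yu \cite{VY} and Li and Xin \cite{LX}, and for the quantum system to Antonelli and Spirito \cite{AS} and Lacroix-Violet and Vasseur \cite{LV}, following J\"ungel \cite{J}. These constructions pass through regularized partial differential equations. They do not provide a convergent numerical method.

For constant viscosity, convergence of a scheme to weak solutions goes back to Karper \cite{K}; see \cite{FLSY} for recent work with heat conduction. Eiter et al.\ \cite{EGLOS} treat capillary fluids with constant viscosity and obtain generalized (energy-variational) solutions, under assumptions on the numerical solution. Much less is known for degenerate viscosity. In one dimension, the particle method of Karafyllis and Papageorgiou \cite{KP} dissipates both functionals and converges. Bresch, Noble and Vila \cite{BNV} developed a relative entropy with the convergence of schemes as a stated aim. In several dimensions the closest result is that of Calgaro, Colombier and Creus\'e \cite{CCC}. They prove discrete BD inequalities for a finite volume approximation of an augmented system, c.f.\ \cite{BDZ}, in which the drift velocity $\nabla\ln\rho$ is an additional unknown. A bound on such an unknown is not by itself a bound on differences of the computed density. To our knowledge, it has remained open whether any scheme in two or three dimensions converges to the weak solutions of \cite{VY,LX,LV}.

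The obstacle is that the BD entropy comes from a cancellation. The gradient of the mass equation contains a second derivative of the velocity, which must match a part of the viscous term. Separate approximations of advection and diffusion match only up to a truncation error, and the entropies do not control that error near vacuum.

In this paper we solve the problem with a discrete entropy analysis similar to that of Gassner, Winters, Hindenlang and Kopriva \cite{GWHK}. To prove that the BR1 scheme is stable, they combine a split form of the advective terms, two-point averages of the variable coefficients, and viscous fluxes written in the entropy variables. Summation-by-parts and the exact product rule for jumps and averages then reproduce each step of the continuous entropy analysis. We apply the same product rule to the advection operator itself. The commutator that results tells us which viscous term to use.

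We show that the approximation satisfies both entropy inequalities and converges if
\begin{itemize}
\item the variables $\sqrt\rho$ and $\sqrt\rho\,u$ are advected in skew-symmetric split form on a staggered grid,
\item the transposed gradient in the stress is defined by the discrete commutator,
\item the rotational part of the stress is weighted by a harmonic mean,
\item the time discretization is implicit in the conservative variables,
\item and, when there is no Bohm term, a linear diffusion is added whose coefficient tends to zero more slowly than the square of the mesh size.
\end{itemize}
The precise statements are Theorems \ref{thm:stab} and \ref{thm:conv}.

Several ingredients are borrowed. The grid is that of Harlow and Welch \cite{HW}. Square root variables were used to preserve kinetic energy in \cite{Mo,RKVV}, and a vanishing diffusion of the conservative variables was used in \cite{FLMS}. Commuting shifts yield Bochner type inequalities on lattices in \cite{EM}, which is close in spirit to our energy identity. Renormalization in the velocity, with a defect bounded by second derivatives of the renormalizing function, is the idea of \cite{VY,LV}. What is new is the discrete stress, the two exact entropy identities that it gives, and the renormalization of a fully discrete scheme up to vacuum.

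We describe the scheme in Sec.~\ref{sec:scheme}. The stability analysis in Sec.~\ref{sec:stab} starts from a one dimensional model, and each discrete computation is preceded by the continuous one. Convergence is proved in Sec.~\ref{sec:conv}, with the longest computation in Appendix~\ref{app}. Conclusions are in Sec.~\ref{sec:concl}.

\subsection{Nomenclature}

\begin{tabular}{ll}
$h,\ \tau,\ \eps$ & Mesh size, time step, artificial diffusion coefficient\\
$\delta_k,\ \av{\cdot}_k,\ \Pi_k$ & Two-point difference quotient, average and product in direction $k$\\
$L[c]$ & Split form advection operator with velocity $c$\\
$U=(\rho,m),\ \hat U$ & A discrete state, and a second state (usually the previous one)\\
$r,\ R_k$ & $\sqrt\rho$ at the nodes and its average at the edges\\
$\zeta_k,\ g_k,\ s_k$ & Discrete $\partial_k r$, discrete $\partial_k\ln r$, relative jump of $r$\\
$M,\ N$ & Discrete $r\nabla u$ and $r\nabla^2\ln r$\\
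$M^s,\ M^a$ & Symmetric and antisymmetric parts of $M$\\
$\|\cdot\|,\ \|\cdot\|_p$ & Norms of $L^2(\Omega)$ and of $L^p((0,T)\times\Omega)$
\end{tabular}

\section{A Split Form Scheme for Flows with Degenerate Viscosity}\label{sec:scheme}

On the torus $\Omega=\mathbb R^d/\mathbb Z^d$, $d\ge1$, we consider
\begin{equation}\label{eq:nse}
\begin{aligned}
\rho_t+\nabla\cdot(\rho u)&=0,\\
(\rho u_k)_t+\nabla\cdot(\rho u_ku)+\partial_k\rho^\gamma&=\sum_{j=1}^d\partial_j\Big(\nu\rho(\partial_ju_k+\partial_ku_j)+\kappa\rho\,\partial_j\partial_k\ln\rho\Big),
\end{aligned}
\end{equation}
with fixed $\gamma>1$, $\nu>0$ and $\kappa\ge0$. The viscous shallow water equations have $d=\gamma=2$ and $\kappa=0$. The quantum NSE have $\kappa>0$.

Let $r=\sqrt\rho$ and $P(\rho)=\rho^\gamma/(\gamma-1)$. The energy and the BD entropy are
\[
E=\int_\Omega\tfrac12|ru|^2+P(\rho)+2\kappa|\nabla r|^2,\qquad
B=\int_\Omega\tfrac12|ru+4\nu\nabla r|^2+P(\rho)+2\kappa|\nabla r|^2 .
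\]
We assume only that their initial values $E_0$ and $B_0$ are finite, that is,
\begin{equation}\label{eq:data}
r_0=\sqrt{\rho_0}\in H^1(\Omega)\cap L^{2\gamma}(\Omega),\qquad r_0u_0\in L^2(\Omega).
\end{equation}
As in \cite{LV}, the quantities $r\nabla u$ and $r\nabla^2\ln r$ are defined by identities that make sense at vacuum.

\begin{definition}\label{def:weak}
A pair $(\rho,u)$ is a \emph{BD weak solution} if $r\in C([0,\infty);L^2)\cap L^\infty(0,\infty;H^1\cap L^{2\gamma})$, $ru\in L^\infty(0,\infty;L^2)$, and there are matrix fields $\MM,\NN\in L^2((0,\infty)\times\Omega)$ with the following properties. In the sense of distributions,
\begin{equation}\label{eq:MN}
r\MM_{kj}=\partial_j(\rho u_k)-2ru_k\partial_jr,\qquad r\NN_{kj}=\tfrac12\partial_j\partial_k\rho-2\partial_jr\,\partial_kr .
\end{equation}
For all $\psi\in C_c^\infty([0,\infty)\times\Omega)$, with $\mathbb S=2\nu\MM^s+2\kappa\NN$,
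\begin{align}
\iint\rho(\psi_t+u\cdot\nabla\psi)+\int\rho_0\psi(0)&=0,\label{eq:wmass}\\
\iint\Big(\rho u_k(\psi_t+u\cdot\nabla\psi)+\rho^\gamma\partial_k\psi-\sum_jr\mathbb S_{kj}\partial_j\psi\Big)+\int\rho_0u_{0,k}\psi(0)&=0.\label{eq:wmom}
\end{align}
For almost every $t>0$,
\begin{equation}\label{eq:went}
\begin{aligned}
E(t)+\int_0^t2\nu\|\MM^s\|^2&\le E_0,\\
B(t)+\int_0^t\Big(2\nu\|\MM^a\|^2+8\nu\gamma\|r^{\gamma-1}\nabla r\|^2+8\nu\kappa\|\NN\|^2\Big)&\le B_0 .
\end{aligned}
\end{equation}
If $\kappa=0$, the field $\NN$ and its identity are omitted.
\end{definition}

\subsection{The Staggered Approximation}

Let $1/h$ be an integer. The \emph{nodes} are $\Lambda=h\mathbb Z^d/\mathbb Z^d$. We identify the \emph{edges} in direction $k$ with their midpoints $\Lambda_k=\Lambda+\frac h2e_k$, and we set $\Lambda_{kj}=\Lambda_k+\frac h2e_j$. Thus $\Lambda_{kj}=\Lambda_{jk}$ and $\Lambda_{kk}=\Lambda$. For a function $f$ on any translate of $\Lambda$, let $f^\pm=f(\cdot\pm\frac h2e_k)$ and
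\[
\delta_kf=\frac{f^+-f^-}{h},\qquad\av f_k=\frac{f^++f^-}2,\qquad\Pi_kf=f^+f^- .
\]
We write $\Delta_h=\sum_j\delta_j^2$ and $\ip{f,g}=h^d\sum fg$. Norms of vectors and matrices include the sum over components. Differences and averages commute. They satisfy summation-by-parts,
\[
\ip{\delta_kf,g}=-\ip{f,\delta_kg},\qquad\ip{\av f_k,g}=\ip{f,\av g_k},
\]
and the exact product and quotient rules
\begin{equation}\label{eq:prod}
\begin{aligned}
\delta_k(fg)&=\av f_k\delta_kg+\av g_k\delta_kf,&\av{fg}_k&=\av f_k\av g_k+\tfrac{h^2}4\delta_kf\,\delta_kg,\\
\Pi_kg\;\delta_k(f/g)&=\av g_k\delta_kf-\av f_k\delta_kg,&\qquad f\delta_kF&=\delta_k(F\av f_k)-\av{F\delta_kf}_k .
\end{aligned}
\end{equation}

Suppose that each $c_j$ lives on the grid of $f$ shifted by $\frac h2e_j$. The split form advection operator is
\[
\begin{aligned}
L[c]f(x)&=\frac12\sum_j\Big(\delta_j(c_j\av f_j)+\av{c_j\delta_jf}_j\Big)(x)\\
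&=\frac1{2h}\sum_j\Big(c_j(x+\tfrac h2e_j)f(x+he_j)-c_j(x-\tfrac h2e_j)f(x-he_j)\Big).
\end{aligned}
\]
The second line shows that
\begin{equation}\label{eq:skew}
2fL[c]f=\sum_j\delta_j(c_j\Pi_jf),\qquad\text{so that}\qquad\ip{f,L[c]f}=0 .
\end{equation}
It also shows that $L[c]f$ is a sum of products of shifts of $c_j$ and $f$. Applying \eqref{eq:prod} to each product gives
\begin{align}
\delta_k(L[c]f)&=L[\av c_k]\delta_kf+L[\delta_kc]\av f_k,\label{eq:comm}\\
\av{L[c]f}_k&=L[\av c_k]\av f_k+\tfrac{h^2}4L[\delta_kc]\delta_kf.\label{eq:avcomm}
\end{align}

A \emph{state} $U=(\rho,m)$ consists of a density $\rho>0$ on $\Lambda$ and momenta $m_k$ on $\Lambda_k$. With $r=\sqrt\rho$ we define on $\Lambda_k$
\[
\begin{gathered}
R_k=\av r_k,\qquad\sigma_k=R_k^2,\qquad\theta_k=\Pi_kr,\qquad\zeta_k=\delta_kr,\qquad g_k=\zeta_k/R_k,\qquad s_k=hg_k,\\
u_k=m_k/\sigma_k,\qquad q_k=R_ku_k,\qquad v_k=u_k+4\nu g_k,\qquad z_k=R_kv_k=q_k+4\nu\zeta_k .
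\end{gathered}
\]
The values of $r$ at the two ends of an edge are $R_k(1\pm s_k/2)$. Hence $|s_k|<2$ and
\begin{equation}\label{eq:elem}
\delta_k\rho=2R_k\zeta_k=2\sigma_kg_k,\qquad\theta_k=\sigma_k-\tfrac{h^2}4\zeta_k^2,\qquad\av\rho_k=\sigma_k+\tfrac{h^2}4\zeta_k^2\le2\sigma_k .
\end{equation}
On $\Lambda_{kj}$ there are two approximations of the density, $W_{kj}$ and $W_{jk}$. We use both, and their harmonic mean:
\[
W_{kj}=\Pi_jR_k,\qquad H_{kj}=\frac{2W_{kj}W_{jk}}{W_{kj}+W_{jk}},\qquad M_{kj}=\frac{W_{kj}\,\delta_ju_k}{\sqrt{H_{kj}}},\qquad N_{kj}=\sqrt{W_{kj}}\,\delta_jg_k .
\]
The discrete stress and the momentum advection term are
\begin{align}
S_{kj}&=2\nu W_{kj}\delta_ku_j+\nu\frac{W_{kj}}{H_{kj}}\big(W_{kj}\delta_ju_k-W_{jk}\delta_ku_j\big)+2\kappa W_{kj}\delta_jg_k,\label{eq:S}\\
\mathcal C_k&=R_k\,L[\av u_k]q_k+q_k\av{L[u]r}_k .\label{eq:C}
\end{align}
The spatial operator $\mathcal F=(\mathcal F_\rho,\mathcal F_1,\dots,\mathcal F_d)$ is
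\[
\mathcal F_\rho=-\sum_j\delta_j(\theta_ju_j)=-2rL[u]r,\qquad\mathcal F_k=-\mathcal C_k-\theta_k\delta_kP'(\rho)+\sum_j\delta_jS_{kj},
\]
and the scheme is
\begin{equation}\label{eq:scheme}
\frac{U^n-U^{n-1}}\tau=\mathcal F(U^n)+\eps\Delta_hU^n,\qquad n\ge1 .
\end{equation}
All stencils are centered, so the truncation error at a smooth solution with positive density is $O(\tau+h^2+\eps)$.

The discrete entropies are
\[
E_h=\tfrac12\|q\|^2+\ip{P(\rho),1}+2\kappa\|\zeta\|^2,\qquad B_h=\tfrac12\|z\|^2+\ip{P(\rho),1}+2\kappa\|\zeta\|^2 .
\]
Their dissipation rates will be
\[
\mathcal D_E=2\nu\|M^s\|^2,\qquad\mathcal D_B=2\nu\|M^a\|^2+4\nu\sum_k\ip{\Gamma_k,1}+8\nu\kappa\|N\|^2,
\]
where, for some $\xi$ between the densities at the ends of the edge,
\begin{equation}\label{eq:Gamma}
\Gamma_k=\theta_kg_k\delta_kP'(\rho)=2\theta_kP''(\xi)\zeta_k^2\ge0 .
\end{equation}

\begin{theorem}[Stability]\label{thm:stab}
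Let $\tau>0$ and $\eps\ge0$. For every state $U^{n-1}$, the scheme \eqref{eq:scheme} has a solution $U^n$ with positive density. Every such solution conserves mass and satisfies
\[
E_h(U^n)+\tau\mathcal D_E(U^n)\le E_h(U^{n-1}),\qquad B_h(U^n)+\tau\mathcal D_B(U^n)\le B_h(U^{n-1}).
\]
\end{theorem}

We extend each grid function as a constant on the cubes of side $h$ centered at its grid points, and we use $U^n$ on the time interval $((n-1)\tau,n\tau]$. For the initial state, $r^0$ is $h$ plus the cube average of $r_0$, and $q_k^0$ is the cube average of $r_0u_{0,k}$. By \eqref{eq:data}, $r^0\to r_0$ in $L^{2\gamma}$, while $\zeta^0\to\nabla r_0$ and $q^0\to r_0u_0$ in $L^2$. Therefore $E_h(U^0)\to E_0$ and $B_h(U^0)\to B_0$. Finally, we collect the velocity components into a vector $w$ at the nodes,
\[
w_k(x)=u_k(x+\tfrac h2e_k).
\]

\begin{theorem}[Convergence]\label{thm:conv}
Let $d\ge1$, $\gamma>1$, $\nu>0$ and $\kappa\ge0$, and assume \eqref{eq:data}. Take any sequence of solutions of \eqref{eq:scheme} with $\eps\ge0$, $\kappa+\eps>0$ and
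\begin{equation}\label{eq:param}
h\to0,\qquad\tau\to0,\qquad\eps\to0,\qquad\frac{h^2}{\kappa+\eps}\to0 .
\end{equation}
Then there are a subsequence and a BD weak solution $(\rho,u)$ such that, for all finite $T$ and $1\le p<\infty$,
\[
r_h\to\sqrt\rho\ \text{ in }L^\infty(0,T;L^2),\qquad m_h\to\rho u\ \text{ in }L^p(0,T;L^1),\qquad w_h\to u\ \text{ a.e.\ on }\{\rho>0\},
\]
and $M_h\rightharpoonup\MM$ in $L^2$. If $\kappa>0$, then also $\zeta_h\to\nabla\sqrt\rho$ in $L^2((0,T)\times\Omega)$.
\end{theorem}

No relation between $\tau$ and $h$ is required. One can take $\eps=0$ if $\kappa>0$, and for example $\eps=h^2|\ln h|$ if $\kappa=0$.

\section{Stability Analysis}\label{sec:stab}

\subsection{The Scheme is BD Stable: Pressureless Flow in 1D}

The mechanism is easiest to see for $d=1$, without pressure and with $\kappa=0$.

\subsubsection{Continuous Entropy Analysis in 1D}

Let $\mathcal L[u]f=\frac12((uf)_x+uf_x)$, which is skew-symmetric. For a smooth solution with positive density, $r$ and $q=ru$ satisfy
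\[
r_t+\mathcal L[u]r=0,\qquad q_t+\mathcal L[u]q=\frac{2\nu}r(\rho u_x)_x=4\nu\mathcal L[u_x]r .
\]
The derivative of the first equation is $(r_x)_t+\mathcal L[u]r_x=-\mathcal L[u_x]r$. The viscous term is thus a multiple of the commutator of $\partial_x$ with $\mathcal L[u]$. It follows that $z=q+4\nu r_x$ solves $z_t+\mathcal L[u]z=0$, and $\|z\|$ is constant.

\subsubsection{A BD Stable Scheme in 1D}

We approximate the mass equation by $\dot r+L[u]r=0$. By \eqref{eq:comm}, the difference quotient $\zeta=\delta r$ satisfies $\dot\zeta+L[\av u]\zeta=-L[\delta u]R$. This dictates the momentum equation
\[
\dot q+L[\av u]q=4\nu L[\delta u]R=\frac{2\nu}R\,\delta(W\delta u),
\]
where the last equality is \eqref{eq:skew}. Then $\dot z+L[\av u]z=0$, so $\|z\|$ is constant. The viscous term that we were forced to choose also dissipates the energy, since $\frac{d}{dt}\frac12\|q\|^2=-2\nu\ip{W,(\delta u)^2}$.

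\subsection{The Scheme is BD Stable: The NSE in Several Dimensions}

\subsubsection{Continuous Entropy Analysis}

With $g=\nabla\ln r$, the stress in \eqref{eq:nse} is
\[
2\nu\rho\,\partial_ku_j+\nu\rho(\partial_ju_k-\partial_ku_j)+2\kappa\rho\,\partial_jg_k .
\]
The commutator now cancels only the first term. The second term dissipates the BD entropy because $g$ has no curl. It must also combine with the first term, which has no sign by itself, to dissipate the energy. The weights in \eqref{eq:S} are chosen so that both facts hold on the grid.

\subsubsection{The Semi-Discrete Identities}

We show that for every state $U$
\begin{equation}\label{eq:ident}
E_h'(U)\,\mathcal F(U)=-\mathcal D_E(U),\qquad B_h'(U)\,\mathcal F(U)=-\mathcal D_B(U).
\end{equation}
Consider the local solution of $\dot U=\mathcal F(U)$ through the given state. Since $m_k=R_kq_k$, the definition \eqref{eq:C} turns this system into
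\begin{equation}\label{eq:rq}
\dot r+L[u]r=0,\qquad\dot q_k+L[\av u_k]q_k=\frac1{R_k}\Big(\sum_j\delta_jS_{kj}-\theta_k\delta_kP'(\rho)\Big).
\end{equation}
We apply $\delta_k$ to the first equation and use \eqref{eq:comm} and \eqref{eq:skew} to get
\begin{equation}\label{eq:zeta}
\dot\zeta_k+L[\av u_k]\zeta_k=-\frac1{2R_k}\sum_j\delta_j(W_{kj}\delta_ku_j).
\end{equation}

Two algebraic facts are needed. First, the quotient rule in \eqref{eq:prod} gives
\begin{equation}\label{eq:sym}
W_{kj}\delta_jg_k=\av{\av r_k}_j\,\delta_j\delta_kr-\av{\delta_kr}_j\av{\delta_jr}_k=W_{jk}\delta_kg_j .
\end{equation}
So the weighted curl in \eqref{eq:S} vanishes on $g$. Second, the harmonic mean gives
\begin{equation}\label{eq:harm}
M_{kj}M_{jk}=\tfrac12(W_{kj}+W_{jk})\,\delta_ju_k\,\delta_ku_j .
\end{equation}

Call the three terms of \eqref{eq:S} $S^{(1)}$, $S^{(2)}$ and $S^{(3)}$. We symmetrize in $k$ and $j$ and use \eqref{eq:harm} to find
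\[
\sum_{k,j}\ip{S^{(1)}_{kj},\delta_ju_k}=2\nu\sum_{k,j}\ip{M_{kj},M_{jk}}=2\nu\|M^s\|^2-2\nu\|M^a\|^2 .
\]
Next, $S^{(2)}_{kj}=2\nu W_{kj}M^a_{kj}/\sqrt{H_{kj}}$. Hence, with \eqref{eq:sym} for the second identity,
\[
\sum_{k,j}\ip{S^{(2)}_{kj},\delta_ju_k}=2\nu\|M^a\|^2,\qquad\sum_{k,j}\ip{S^{(2)}_{kj},\delta_jg_k}=0 .
\]
The part that $E_h$ and $B_h$ have in common is computed from the mass equation, \eqref{eq:zeta} and \eqref{eq:sym}:
\begin{equation}\label{eq:pot}
\begin{aligned}
\frac d{dt}\Big(\ip{P(\rho),1}+2\kappa\|\zeta\|^2\Big)&=\sum_k\ip{\theta_k\delta_kP'(\rho),u_k}+2\kappa\sum_{k,j}\ip{W_{kj}\delta_jg_k,\delta_ku_j}\\
&=\sum_k\ip{\theta_k\delta_kP'(\rho),u_k}+\sum_{k,j}\ip{S^{(3)}_{kj},\delta_ju_k}.
\end{aligned}
\end{equation}

We now test the second equation of \eqref{eq:rq} with $q_k$. We also add $4\nu$ times \eqref{eq:zeta} to that equation, which removes $S^{(1)}$, and test with $z_k$. The advective terms vanish by \eqref{eq:skew}, leaving
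\[
\begin{aligned}
\frac d{dt}\frac12\|q\|^2&=-\sum_{k,j}\ip{S_{kj},\delta_ju_k}-\sum_k\ip{\theta_k\delta_kP'(\rho),u_k},\\
\frac d{dt}\frac12\|z\|^2&=-\sum_{k,j}\ip{S^{(2)}_{kj}+S^{(3)}_{kj},\delta_ju_k+4\nu\delta_jg_k}-\sum_k\ip{\theta_k\delta_kP'(\rho),u_k+4\nu g_k}.
\end{aligned}
\]
Adding \eqref{eq:pot} to each line gives \eqref{eq:ident}.

\subsubsection{The Fully Discrete Inequalities}

The time step and the artificial diffusion are both handled by convexity. Regard $\sigma_k$ as a function of the densities at the ends of its edge. It is homogeneous of degree one, and its derivative at $\rho$ is $\sigma_k'\cdot f=R_k\av{f/r}_k$. Let $\hat U$ be any other state. Inserting the end values $R_k(1\pm s_k/2)$ and $\hat R_k(1\pm\hat s_k/2)$ gives
\begin{equation}\label{eq:b}
\sigma_k'\cdot\rho=\sigma_k,\qquad\sigma_k'\cdot\hat\rho=\hat\sigma_k+b_k(\hat U),\qquad b_k(\hat U)=\hat\sigma_k\frac{(s_k-\hat s_k)^2}{4-s_k^2}\ge0 .
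\end{equation}
So $\sigma_k$ is concave, and by \eqref{eq:elem} $\zeta_k^2$ is convex. For the kinetic energy $\mathcal K=\frac12q_k^2=m_k^2/(2\sigma_k)$ of an edge, \eqref{eq:b} yields
\[
\mathcal K(\hat U)-\mathcal K(U)-\mathcal K'(U)(\hat U-U)=\tfrac12\hat\sigma_k(\hat u_k-u_k)^2+\tfrac12b_k(\hat U)u_k^2 .
\]
With $P(\hat\rho|\rho)=P(\hat\rho)-P(\rho)-P'(\rho)(\hat\rho-\rho)\ge0$, it follows that
\begin{equation}\label{eq:convex}
E_h(\hat U)-E_h(U)-E_h'(U)(\hat U-U)\ge\frac12\sum_k\ip{\hat\sigma_k,(\hat u_k-u_k)^2}+\ip{P(\hat\rho|\rho),1}.
\end{equation}
The quantity $\sigma_kv_k=m_k+2\nu\delta_k\rho$ is linear in $U$. Therefore \eqref{eq:convex} also holds with $(B_h,v)$ in place of $(E_h,u)$.

Take for $\hat U$ the $2d$ translates of $U$ by $\pm he_j$, which have the same energy as $U$, and sum. This gives
\[
E_h'(U)\Delta_hU\le-\sum_{k,j}\ip{\av{\sigma_k}_j,(\delta_ju_k)^2}.
\]
Then take $U=U^n$ and $\hat U=U^{n-1}$, and use \eqref{eq:scheme} and \eqref{eq:ident}:
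\begin{multline}\label{eq:full}
E_h(U)+\tau\mathcal D_E(U)+\tau\eps\sum_{k,j}\ip{\av{\sigma_k}_j,(\delta_ju_k)^2}\\
+\frac12\sum_k\ip{\hat\sigma_k,(u_k-\hat u_k)^2}+\ip{P(\hat\rho|\rho),1}\le E_h(\hat U).
\end{multline}
The same inequality holds with $(B_h,\mathcal D_B,v)$ in place of $(E_h,\mathcal D_E,u)$. Mass is conserved because the density equation is in flux form.

It remains to show that a solution exists. Replace $\tau$ by $\lambda\tau$ with $0\le\lambda\le1$, and consider the zeros of $U-\hat U-\lambda\tau(\mathcal F(U)+\eps\Delta_hU)$ in the open set $\{\rho>0\}$. Mass conservation and \eqref{eq:full} bound $\rho$ and $q$, hence $m$, independently of $\lambda$. On the edges that meet a node $x$ we have $|\theta_ju_j|\le2r(x)|q_j|$. The density equation therefore gives
\[
\hat\rho(x)\le\Big(1+\frac{2d\tau\eps}{h^2}\Big)\rho(x)+\frac{4d\tau}h\,r(x)\max|q| ,
\]
which bounds $\rho(x)$ away from zero. All zeros thus lie in a compact subset of $\{\rho>0\}$. The Brouwer degree on a neighborhood of that set is one for $\lambda=0$, and so also for $\lambda=1$. This proves Theorem \ref{thm:stab}.

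\subsection{What is the Artificial Diffusion For?}\label{sec:rough}

Stability does not need $\eps>0$. We use the diffusion, or the Bohm term if there is one, to show that nodes near which the density has a large relative jump can be neglected.

From now on we fix $T$, assume \eqref{eq:param} with $\eps\le1$, and let a hat denote the previous time level. Constants $C$ do not depend on $h$, $\tau$ or $\eps$. We sum \eqref{eq:full} and its BD version over $n$. Since $4\nu g=v-u$ and $W_{kj}\le\av{\sigma_k}_j$, we get
\begin{gather}
\sup_t\Big(\|q\|+\|\zeta\|+\ip{\rho^\gamma,1}\Big)+\|M\|_2+\|\Gamma\|_1+(\kappa+\eps)\|N\|_2^2\le C,\label{eq:bounds}\\
\sum_n\Big(\sum_k\ip{\hat\sigma_k,(u_k-\hat u_k)^2+(g_k-\hat g_k)^2}+\ip{P(\hat\rho|\rho),1}\Big)\le C.\label{eq:tbounds}
\end{gather}
In particular, $\|hN\|_2\to0$.

The next lemma is a grid version of a known inequality for $\nabla\rho^{1/4}$, see \cite{J}.

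\begin{lemma}\label{lem:L4}
For every state, $\|\zeta_kg_k\|\le6\|N_{kk}\|$ and $\|\delta_k\zeta_k\|\le8\|N_{kk}\|$.
\end{lemma}
\begin{proof}
We drop the index $k$. By \eqref{eq:elem}, summation-by-parts and $|\delta(g^3)|\le3\av{g^2}|\delta g|$,
\[
\|\zeta g\|^2=\tfrac12\ip{\delta\rho,g^3}\le\tfrac32\ip{\rho|\delta g|,\av{g^2}}\le\tfrac32\|r\delta g\|\ip{\av\rho,g^4}^{1/2}\le3\|r\delta g\|\,\|\zeta g\| .
\]
Both edges at a node have $R\ge r/2$. So $\rho\le4W_{kk}$ and $\|r\delta g\|\le2\|N_{kk}\|$, which proves the first claim. On those two edges $\zeta=Rg=rg\pm\frac h2\zeta g$. Hence $\delta\zeta=r\delta g+\av{\zeta g}$, and the second claim follows.
\end{proof}

For a node $x$, let $Q(x)$ and $Q^*(x)$ be the closed cubes centered at $x$ with half-widths $2h$ and $3h$. Let $f^*(x)$ be the maximum of $|f|$ over all components and all grid points in $Q^*(x)$. Then $\|f^*\|\le C\|f\|$.

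\begin{lemma}\label{lem:path}
Let $0<c<2$, and let $Q$ be $Q(x)$ or $Q^*(x)$. If $Q$ contains an edge with $|s|>c$, then it contains an edge $e$ with $|s_e|>c$ and $\max_Qr\le C(c,d)R_e$.
\end{lemma}
\begin{proof}
Start at a node where $r$ is largest. Follow a shortest path in $Q$ to the set of endpoints of edges of $Q$ with $|s|>c$. The path has at most $6d$ steps, and each step changes $r$ by a factor of at most $(2+c)/(2-c)$. On the edge that is reached, $R_e$ is at least half the last value of $r$.
\end{proof}

We call $x$ \emph{rough} if some edge in $Q^*(x)$ has $|s|>1/4$, and \emph{smooth} otherwise. Set
\[
\eta=r^*/h\ \text{ at rough nodes},\qquad\eta=0\ \text{ at smooth nodes}.
\]
An edge with $|s_e|>1/4$ has $R_e/h=|\zeta_e/s_e|\le16h|\zeta_eg_e|$. The two lemmas therefore give
\begin{equation}\label{eq:eta}
\|\eta\|_2\le C\|hN\|_2\longrightarrow0 .
\end{equation}
Thus the mass at rough nodes, integrated in time, is $o(h^2)$. This is small enough to allow a cutoff whose gradient has size $1/h$.

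\section{Convergence Analysis}\label{sec:conv}

\subsection{Continuous Renormalization}

The entropies bound $\rho u\otimes u$ only in $L^1$, so this term may concentrate. Following \cite{LV}, we truncate the velocity before passing to the limit. For $\vp\in C_c^\infty(\mathbb R^d)$, a smooth solution with stress $S$ satisfies
\[
(\rho\vp(u))_t+\sum_j\partial_j\Big(\rho u_j\vp(u)-\sum_kS_{kj}\partial_k\vp(u)\Big)+\nabla\vp(u)\cdot\nabla\rho^\gamma=-\sum_{k,j,l}S_{kj}\,\partial_k\partial_l\vp(u)\,\partial_ju_l .
\]
The right side is bounded in $L^1$ by $C\|\nabla^2\vp\|_\infty$. It disappears when $\vp$ approaches a linear function.

\subsection{A Renormalized Equation for the Scheme}

The scheme has no exact chain rule, and its velocity components carry different densities. We therefore also remove the rough nodes, and we remove large densities so that the pressure cannot concentrate. Define
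\[
\varsigma(x)=\max_{e\subset Q(x)}|s_e|,\qquad\chi=\min\{1,(2-2\varsigma)_+\},\qquad Y=\zeta^*+M^*+\kappa N^*,\qquad\alpha=\frac{hY}r .
\]
By \eqref{eq:bounds}, $\|Y\|_2+\|q^*\|_2+\|r^*\|_2\le C$. If $x$ is smooth, then $\chi=1$ at $x$ and at its neighbors $x\pm he_j$.

Suppose that $\chi(x)>0$, so that $\varsigma(x)<1$, and write $r=r(x)$. The definitions give the following local facts.
\begin{itemize}
\item[(L1)] Each value of $r$, $R$, $\sqrt\theta$, $\sqrt W$ or $\sqrt H$ that is formed from nodes of $Q(x)$ lies between $r/C$ and $Cr$, and differs from $r$ by at most $C\varsigma r$. Moreover, $\varsigma\le C\min\{1,\alpha\}$.
\item[(L2)] Each difference formed from edges of $Q(x)$ satisfies $h|\delta_ju_k|\le C\alpha$. Hence $|u_k-w_k(x)|\le C\alpha$ on all edges of $Q(x)$ in direction $k$.
\item[(L3)] At the points $x+\frac h2e_k\pm\frac h2e_j$ we have $|S_{kj}|\le CrY$ and $|S_{kj}-r(2\nu M^s_{kj}+2\kappa N_{kj})|\le ChY^2$.
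\end{itemize}
Note that $\rho\alpha^2/h=hY^2$, which tends to zero in $L^1$.

Fix a smooth function $a_1$ with $0\le a_1\le1$, $a_1=1$ on $[0,1]$ and $a_1=0$ on $[2,\infty)$. For $K\ge1$ and $\vp\in C_c^\infty(\mathbb R^d)$, set $a(\rho)=a_1(\rho/K)$ and
\[
\omega_k=\chi\frac{\rho}{\sigma_k}=\chi\Big(1-\frac{s_k}2\Big)^2,\qquad f=\chi a(\rho)\vp(w),\qquad f_k=\omega_ka(\rho)\partial_k\vp(w),\qquad\beta=\rho f .
\]
Here and below, the terms of the $k$th momentum equation are attached to the node $x$ by evaluating them at $x+\frac h2e_k$, as in the definition of $w$. We write $Df=(f-\hat f)/\tau$.

We call a sequence \emph{negligible} if it tends to zero in $L^1((0,T)\times\Omega)$. We call a sequence $\mathcal R$ \emph{admissible} if
\[
\limsup_{h\to0}\|\mathcal R\|_1\le C\|\nabla^2\vp\|_\infty+C_\vp K^{(1-\gamma)/2},
\]
where $C$ is independent of $\vp$ and $K$, and $C_\vp$ is independent of $K$. Constants in $O(\cdot)$ may depend on both $\vp$ and $K$.

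\begin{proposition}\label{prop:ren}
There are negligible $\Phi_j$ and an admissible $\mathcal R$ such that
\begin{equation}\label{eq:ren}
D\beta+\sum_j\delta_j\Big(\theta_ju_j\av f_j-\sum_kS_{kj}\av{f_k}_j+\Phi_j\Big)+\sum_kf_k\theta_k\delta_kP'(\rho)=\mathcal R .
\end{equation}
Moreover, $\|\delta_j\beta\|_1=O(1)$, and up to a negligible term
\begin{equation}\label{eq:grad}
\delta_j\big(\chi\rho\vp(w)\big)=\chi r\Big(2\vp(w)\zeta_j+\sum_k\partial_k\vp(w)M_{kj}\Big),
\end{equation}
where the differences are taken between $x$ and $x+he_j$, and $\chi$, $r$, $w$ on the right are taken at $x$.
\end{proposition}

The proof is in Appendix \ref{app}. Where $\chi>0$, (L1) also gives
\begin{equation}\label{eq:local}
\theta_ju_j=rq_j+O(hYq^*)\ \text{ at }x\pm\tfrac h2e_j,\qquad f_k\theta_k\delta_kP'(\rho)=2\gamma f_kr^{2\gamma-1}\zeta_k+O(hY^2).
\end{equation}
In the second relation we used that $\rho\le2K$ where $f_k\ne0$. With (L3), this shows that the fluxes and the pressure term in \eqref{eq:ren} are bounded in $L^1$.

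\subsection{Compactness}

In the rest of this section, discrete quantities carry the subscript $h$ and limits do not. We pass to subsequences freely, with a diagonal argument for $T\to\infty$. Shifts by $O(h)$ change neither strong nor weak $L^2$ limits.

\emph{Density.} By \eqref{eq:elem} and \eqref{eq:bounds}, $\rho_h$ is bounded in $L^\infty(0,T;BV)$. Its spatial mollification at scale $\ell$ is therefore within $C\ell$ of $\rho_h$ in $L^\infty(0,T;L^1)$. The mass flux $\theta_ju_j-\eps\delta_j\rho$ is bounded in $L^\infty(0,T;L^1)$, because $|\theta_ju_j|\le R_j|q_j|$. So the mollification changes by at most $C_\ell(|t-t'|+\tau)$ between times $t$ and $t'$. The Arzel\`a-Ascoli argument gives $\rho_h\to\rho$ in $L^\infty(0,T;L^1)$, with $\rho\in C([0,T];L^1)$. Since $|r_h-r|^2\le|\rho_h-\rho|$,
\[
r_h\to r\ \text{ in }L^\infty(0,T;L^2)\text{ and a.e.},\qquad\zeta_h\rightharpoonup\nabla r,\quad q_h\rightharpoonup q,\quad M_h\rightharpoonup\MM\ \text{ in }L^2 .
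\]
If $\kappa>0$, also $N_h\rightharpoonup\NN$. The functions $R_k$, $\theta_k/R_k$ and $\sqrt{W_{kj}}$ lie between shifts of $r_h$, so they converge to $r$ in $L^2$.

We may assume that $h\eta_h\to0$ and $hY_h\to0$ almost everywhere. At rough nodes $h\eta_h\ge r_h$. Hence almost every point of $\{r>0\}$ eventually belongs to the cube of a smooth node, and with (L1)
\begin{equation}\label{eq:chi}
\chi_h\to1,\qquad\varsigma_h\to0\qquad\text{a.e.\ on }\{r>0\}.
\end{equation}

\emph{Velocity.} Fix $\vp$ and $K$. By Proposition \ref{prop:ren}, $\beta_h$ is bounded in $L^\infty$ and in $L^1(0,T;BV)$. By \eqref{eq:ren}, each spatial mollification of $\beta_h$ is bounded in $BV((0,T)\times\Omega)$. Thus $\beta_h$ is relatively compact in $L^1$.

We apply this for all integers $K$ and a countable set of $\vp$ that is dense in $C_0(\mathbb R^d)$, and extract almost everywhere convergent subsequences. By \eqref{eq:chi}, $\vp(w_h)$ converges a.e.\ on $\{r>0\}$ for all these $\vp$. So $w_h$ converges there in $\mathbb R^d\cup\{\infty\}$. The limit is finite a.e.\ by Fatou's lemma, because $\|r_hw_h\|\le2\|q_h\|$. We call it $u$, and set $u=0$ on $\{r=0\}$.

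On $\{r>0\}$ the shifted functions $q_{h,k}=R_{h,k}w_{h,k}$ converge a.e.\ to $ru_k$. Hence $q=ru$ there, and $rq=\rho u$ everywhere. The momentum $m_{h,k}=R_{h,k}q_{h,k}$ is the product of a sequence that converges in $L^2$ and one that is bounded in $L^2$. It is therefore equi-integrable, and it tends to zero in $L^1(\{r=0\})$. Vitali's theorem gives $m_h\to\rho u$ in $L^1$. The bound in $L^\infty(0,T;L^1)$ improves this to $L^p(0,T;L^1)$.

\emph{Density gradient for $\kappa>0$.} By Lemma \ref{lem:L4}, $\delta_k\zeta_{h,k}\rightharpoonup\partial_k^2r$ in $L^2$. Then
\[
\|\zeta_{h,k}\|_2^2=-\int_0^T\ip{r_h,\delta_k\zeta_{h,k}}\longrightarrow-\iint r\,\partial_k^2r=\|\partial_kr\|_2^2,
\]
so $\zeta_h\to\nabla r$ strongly.

\subsection{The Limit is a BD Weak Solution}

\emph{Mass.} The flux $\theta_ju_j=(\theta_j/R_j)q_j$ converges weakly to $rq_j=\rho u_j$, and $\eps\Delta_h\rho_h\to0$ in distributions. This gives \eqref{eq:wmass}.

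\emph{Entropy inequalities.} Theorem \ref{thm:stab} gives $E_h(t)+\int_0^t\mathcal D_E\le E_h(U^0)$ for all $t$, and likewise for $B_h$. We integrate against a nonnegative function of $t$, and use weak lower semicontinuity for the quadratic terms and Fatou's lemma for $P$. On $\{r=0\}$ both $ru$ and $\nabla r$ vanish a.e. Therefore $|ru|\le|q|$ and $|ru+4\nu\nabla r|\le|q+4\nu\nabla r|$.

Only the pressure dissipation needs more. By \eqref{eq:Gamma} and \eqref{eq:chi}, after the shift to the nodes, $\Gamma_{h,k}=c_h\zeta_{h,k}^2$ with $c_h\ge0$ and $c_h\to2\gamma r^{2\gamma-2}$ a.e.\ on $\{r>0\}$. For each $\ell>0$, the functions $\min\{c_h,\ell\}^{1/2}1_{\{r>0\}}\zeta_{h,k}$ converge weakly in $L^2$ to $\min\{2\gamma r^{2\gamma-2},\ell\}^{1/2}\partial_kr$. Lower semicontinuity and $\ell\to\infty$ complete the proof of \eqref{eq:went}. The integrability required in Definition \ref{def:weak} follows. Since $r^\gamma$ and $r^{\gamma-1}\nabla r$ are square integrable, truncation of $r$ also gives
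\begin{equation}\label{eq:gradp}
\nabla\rho^\gamma=2\gamma r^{2\gamma-1}\nabla r\in L^1((0,T)\times\Omega).
\end{equation}

\emph{Momentum.} We test \eqref{eq:ren} with the nodal values of $\psi\in C_c^\infty([0,T)\times\Omega)$ and sum by parts in space and time. We move the averages from $f$ and $f_k$ to the other factors, and insert (L3) and \eqref{eq:local}. By \eqref{eq:chi}, the functions $\beta_h$, $r_hf_h$, $r_hf_{h,k}$ and $r_h^{2\gamma-1}f_{h,k}$ converge a.e.\ on $\{r>0\}$. They tend to zero a.e.\ on $\{r=0\}$, and they are bounded. So they converge strongly in $L^2$. They multiply shifts of $q_h$, $M_h$, $\kappa N_h$ and $\zeta_h$, which converge weakly. The strong convergence of $r^0$, $\zeta^0$ and $q^0$ gives $\beta_h^0\to\rho_0a(\rho_0)\vp(u_0)$ in $L^1$. In the limit,
\begin{multline*}
\bigg|\iint a(\rho)\Big(\rho\vp(u)(\psi_t+u\cdot\nabla\psi)-\sum_{k,j}r\mathbb S_{kj}\partial_k\vp(u)\partial_j\psi-\psi\,\nabla\vp(u)\cdot\nabla\rho^\gamma\Big)\\
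+\int\rho_0a(\rho_0)\vp(u_0)\psi(0)\bigg|\le\Big(C\|\nabla^2\vp\|_\infty+C_\vp K^{(1-\gamma)/2}\Big)\|\psi\|_\infty .
\end{multline*}
First let $K\to\infty$, using \eqref{eq:gradp} and dominated convergence. Then take
\begin{equation}\label{eq:phil}
\vp(y)=\lambda\vp_1(y/\lambda),\qquad\vp_1\in C_c^\infty(\mathbb R^d),\quad\vp_1(y)=y_k\text{ for }|y|\le1 .
\end{equation}
These functions satisfy $|\vp(y)|\le C|y|$, $|\nabla\vp|\le C$ and $|\nabla^2\vp|\le C/\lambda$. Dominated convergence as $\lambda\to\infty$ gives \eqref{eq:wmom}.

\emph{The tensors.} Since $r_h\to r$ in $L^2$, we can pass to the limit in \eqref{eq:grad} in the same way:
\[
\partial_j(\rho\vp(u))=2r\vp(u)\partial_jr+r\sum_k\partial_k\vp(u)\MM_{kj}.
\]
The choice \eqref{eq:phil} and $\lambda\to\infty$ give the first identity in \eqref{eq:MN}. For $\kappa>0$ we use the exact discrete relation
\[
\tfrac12\delta_j\delta_k\rho=\delta_j(R_k^2g_k)=\sqrt{W_{kj}}\,N_{kj}+2\av{\zeta_k}_j\av{\zeta_j}_k .
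\]
Because $\zeta_h$ and $\sqrt{W_h}$ converge strongly, its limit is the second identity in \eqref{eq:MN}. This proves Theorem \ref{thm:conv}.

\begin{remark}
The argument uses no existence theorem for \eqref{eq:nse} or for a regularization of it. It therefore also constructs weak solutions in a single limit, without drag terms, cold pressure or the Mellet-Vasseur inequality.
\end{remark}

\section{Conclusions}\label{sec:concl}

We have shown that a split form approximation of the NSE with viscosity $\nu\rho$ can keep both the energy and the BD entropy in any dimension. The product rule for two-point differences and averages determines the transposed part of the stress. A harmonic weight in the rotational part then makes both viscous dissipation rates sums of squares. The two entropies are convex in the conservative variables, so the inequalities survive implicit time stepping with any step size.

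These estimates are enough for convergence to global weak solutions, for all $\gamma>1$, for large data with vacuum, and with or without the Bohm term. The convergence is along subsequences. The whole sequence converges for any data for which the BD weak solution is unique.

The construction has limits. It uses a uniform periodic grid and a viscosity that is linear in the density. It is formally second order in space, apart from the term $\eps$ when $\kappa=0$. The scheme conserves mass exactly, but its momentum equation is not in conservation form; momentum conservation is recovered in the limit. We do not know whether both entropies can be kept on curvilinear meshes or at higher order.

\appendix
\section{Proof of the Discrete Renormalized Equation}\label{app}

We prove Proposition \ref{prop:ren}. All quantities are discrete. Define at the nodes
\[
Z=\frac1\tau\sum_{e\subset Q(x)}\hat\sigma_e(s_e-\hat s_e)^2,\qquad V=\frac1\tau\sum_k\hat\sigma_k(w_k-\hat w_k)^2,\qquad G=\frac1\tau P(\hat\rho|\rho).
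\]
By \eqref{eq:tbounds}, $\|Z\|_1\le Ch^2$ and $\|V\|_1+\|G\|_1\le C$. By \eqref{eq:eta}, the product of $\eta$ with any sequence bounded in $L^2$ is negligible. So are $Z$ and $(h+\eps)Y^2$. At rough nodes, $r\le h\eta$. We set
\[
f_0=\chi\rho a'(\rho)\vp(w).
\]

\subsection{The Time Difference}

We show that
\begin{equation}\label{eq:A1}
D\beta=(f+f_0)D\rho+\sum_kf_k\hat\sigma_kDu_k+\text{admissible}.
\end{equation}
With $A(\rho)=\rho a(\rho)$,
\begin{equation}\label{eq:A2}
D\beta=\chi\vp(w)\,DA(\rho)+\vp(w)A(\hat\rho)\,D\chi+\hat\chi A(\hat\rho)\,D\vp(w).
\end{equation}

\emph{First term.} Since $|A''|\le CK^{1-\gamma}P''$, Taylor's formula gives $|DA(\rho)-A'(\rho)D\rho|\le CK^{1-\gamma}G$. Also $\chi\vp(w)A'(\rho)=f+f_0$.

\emph{Second term.} We claim that $\hat\rho D\chi=D(\chi\rho)-\chi D\rho$ is negligible. As a function of the densities in $Q(x)$, $\chi\rho$ is locally Lipschitz and homogeneous of degree one. It vanishes unless these densities are all comparable. It is therefore globally Lipschitz on the positive orthant. At a rough node, the mass equation then gives
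\[
|\hat\rho D\chi|\le C\max_{Q(x)}|D\rho|\le C\Big(\frac{r^*q^*}h+\eps\frac{(r^*)^2}{h^2}\Big)=C(\eta q^*+\eps\eta^2).
\]
At a smooth node $\chi=1$, and $D\chi\ne0$ requires $\hat\varsigma>1/2$. Lemma \ref{lem:path}, at the previous time level, gives an edge in $Q(x)$ with $|\hat s_e|>1/2$ and $\hat\rho\le C\hat\sigma_e$. On that edge $|s_e-\hat s_e|>1/4$. Hence $|\hat\rho D\chi|\le CZ$.

\emph{Third term.} Write $a=a(\rho)$ and $\hat a=a(\hat\rho)$. For each $k$ we have $\hat\chi A(\hat\rho)=\hat\omega_k\hat a\hat\sigma_k$ and $\hat\omega_k\le4$. Taylor's formula gives
\[
\Big|\hat\chi A(\hat\rho)D\vp(w)-\sum_k\hat\omega_k\hat a\,\partial_k\vp(w)\,\hat\sigma_kDu_k\Big|\le C\|\nabla^2\vp\|_\infty V .
\]
It remains to replace $\hat\omega_k\hat a$ by $\omega_ka$. We claim that
\begin{equation}\label{eq:A3}
\hat\sigma_k(\omega_ka-\hat\omega_k\hat a)^2\le2\hat\sigma_k(\omega_k-\hat\omega_k)^2+8\hat\rho(a-\hat a)^2\le C\tau(Z+K^{1-\gamma}G).
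\end{equation}
Given this, the replacement costs at most $C_\vp V^{1/2}(Z+K^{1-\gamma}G)^{1/2}$, which is admissible, and \eqref{eq:A1} follows.

The first inequality in \eqref{eq:A3} uses $\hat\sigma_k\hat\omega_k^2\le4\hat\rho$. For the second, note that $\omega_k$ is a Lipschitz function of the $s_e$ in $Q(x)$. If $\hat\varsigma\le3/2$, all $\hat\sigma_e$ in $Q(x)$ are comparable, so $\hat\sigma_k(\omega_k-\hat\omega_k)^2\le C\tau Z$. If $\hat\varsigma>3/2$, then $\hat\omega_k=0$, and $\omega_k\ne0$ requires $\varsigma<1$. Lemma \ref{lem:path} then gives an edge with $\hat\sigma_k\le C\hat\sigma_e$ and $|s_e-\hat s_e|>1/2$, and the same bound holds.

Finally, we need $\hat\rho(a-\hat a)^2\le CK^{1-\gamma}P(\hat\rho|\rho)$. By scaling we may take $K=1$. Let $I$ be the intersection of $[1,2]$ with the interval between $\rho$ and $\hat\rho$. Then $|a-\hat a|\le C|I|$, while
\[
P(\hat\rho|\rho)\ge\int_I|\hat\rho-y|P''(y)\,dy\ge\frac1C\Big(|I|^2+(\hat\rho-2)_+|I|\Big)\ge\frac1C\hat\rho|I|^2 .
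\]
This proves \eqref{eq:A3}.

\subsection{The Velocity Equation}

We apply $u_k\sigma_k'$ to the mass equation and subtract the result from the $k$th momentum equation. For any state $\tilde U$, \eqref{eq:b} gives
\[
\tilde m_k-m_k-u_k\,\sigma_k'\cdot(\tilde\rho-\rho)=\tilde\sigma_k(\tilde u_k-u_k)-u_kb_k(\tilde U).
\]
We use this with $\tilde U=\hat U$ for the time difference, and with the translates $U^{\pm j}=U(\cdot\pm he_j)$ for the Laplacian. For the latter,
\[
\frac1{h^2}\sum_\pm\sigma_k^{\pm j}(u_k^{\pm j}-u_k)=\delta_j(\av{\sigma_k}_j\delta_ju_k)+\av{\delta_j\sigma_k\,\delta_ju_k}_j .
\]
For the advective terms, $u_k\sigma_k'\cdot(2rL[u]r)=2q_k\av{L[u]r}_k$. By \eqref{eq:C}, \eqref{eq:avcomm} and the two-point form of $L$,
\[
\begin{aligned}
\mathcal C_k-2q_k\av{L[u]r}_k&=R_kL[\av u_k]q_k-q_kL[\av u_k]R_k-\tfrac{h^2}4q_kL[\delta_ku]\zeta_k\\
&=\sum_j\av{W_{kj}\av{u_j}_k\delta_ju_k}_j-\tfrac{h^2}4q_kL[\delta_ku]\zeta_k .
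\end{aligned}
\]
With $\tilde S_{kj}=S_{kj}+\eps\av{\sigma_k}_j\delta_ju_k$, we obtain the exact equation
\begin{multline*}
\hat\sigma_kDu_k+\sum_j\av{W_{kj}\av{u_j}_k\delta_ju_k}_j+\theta_k\delta_kP'(\rho)-\sum_j\delta_j\tilde S_{kj}\\
=\frac{h^2}4q_kL[\delta_ku]\zeta_k+\eps\sum_j\av{\delta_j\sigma_k\,\delta_ju_k}_j-\frac{u_k}\tau b_k(\hat U)-\frac{\eps u_k}{h^2}\sum_{j,\pm}b_k(U^{\pm j}).
\end{multline*}
Where $f_k\ne0$ we have $\chi>0$, $|s_k|<1$ and $u_k=O(1)$. By (L1) and (L2), the four terms on the right are then $O(hY^2)$, $O(\eps Y^2)$, $O(Z)$ and $O(\eps\rho\varsigma^2/h^2)=O(\eps Y^2)$. Inserting this equation and the mass equation into \eqref{eq:A1} gives
\begin{equation}\label{eq:A4}
D\beta+X+\sum_kf_k\theta_k\delta_kP'(\rho)=\eps(f+f_0)\Delta_h\rho+\sum_{k,j}f_k\delta_j\tilde S_{kj}+\text{admissible},
\end{equation}
where
\[
X=(f+f_0)\sum_j\delta_j(\theta_ju_j)+\sum_{k,j}f_k\av{W_{kj}\av{u_j}_k\delta_ju_k}_j .
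\]

\subsection{The Advective Terms}

On the edges $x\pm\frac h2e_j$ we have $\theta_j=\rho(x)\pm hr(x)\zeta_j$. Hence $\delta_j(\theta_ju_j)=\rho\delta_ju_j+2r\av{\zeta_ju_j}_j$. We use this in the term with $f_0$, and the last rule of \eqref{eq:prod} in the term with $f$. The result is
\[
X=\sum_j\delta_j(\theta_ju_j\av f_j)+f_0\rho\sum_j\delta_ju_j+\frac12\sum_{j,\pm}X_j^\pm,
\]
\[
X_j^\pm=2f_0r\,\zeta_ju_j+\sum_kf_kW_{kj}\av{u_j}_k\delta_jw_k-\theta_ju_j\delta_jf .
\]
In $X_j^\pm$ the factors $f_0$, $r$ and $f_k$ are taken at $x$, and the others between $x$ and $x\pm he_j$.

By (L2), the term $f_0\rho\sum_j\delta_ju_j$ is bounded by $C_\vp rY1_{\{\rho\ge K\}}\le C_\vp K^{(1-\gamma)/2}r^\gamma Y$. It is admissible. We show that $X_j^\pm$ is negligible.

At a rough node, the last term of $X_j^\pm$ is $O(r^*q^*/h)=O(\eta q^*)$. The other two vanish unless $\chi>0$ and $w(x)\in\operatorname{supp}\vp$. In that case they are $O(rY(1+\alpha))=O(h\eta Y+hY^2)$.

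At a smooth node, $\chi=1$ at $x$ and at $x\pm he_j$. Then $X_j^\pm$ vanishes unless $w$ lies in $\operatorname{supp}\vp$ at one of these two nodes. In that case, by (L2), all velocities in $Q(x)$ are $O(1+\alpha)$. The product $a(\rho)\vp(w)$ has bounded first and second derivatives with respect to $(\ln r,w)$, and these variables change by $O(\alpha)$ between the two nodes. Thus
\[
\delta_jf=2f_0\,\delta_j\ln r+a(\rho)\sum_k\partial_k\vp(w)\,\delta_jw_k+O\big(\min\{\alpha,\alpha^2\}/h\big).
\]
By (L1) and (L2),
\[
r\zeta_j-\theta_j\delta_j\ln r=O(\rho\varsigma^2/h),\qquad\omega_kW_{kj}\av{u_j}_k-\theta_ju_j=O\big(\rho\varsigma(1+\alpha)+\rho\alpha\big)=O(\rho\alpha).
\]
Since $\delta_jw_k=O(\alpha/h)$ and $\varsigma\le C\min\{1,\alpha\}$, we conclude that
\[
X_j^\pm=\frac\rho h\,O\Big((1+\alpha)\varsigma^2+\alpha^2+(1+\alpha)\min\{\alpha,\alpha^2\}\Big)=O(\rho\alpha^2/h)=O(hY^2).
\]

\subsection{The Diffusive Terms}

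We apply the last rule of \eqref{eq:prod} to both terms on the right of \eqref{eq:A4}.

The first term gives the flux $\eps\delta_j\rho\,\av{f+f_0}_j=O(\eps R_j|\zeta_j|)$, which is negligible. Its remainder $\eps\av{\delta_j\rho\,\delta_j(f+f_0)}_j$ is $O(\eps\eta^2)$ at rough nodes. At smooth nodes $\delta_j\rho=O(rY)$ and $\delta_j(f+f_0)=O(Y/r)$, so the remainder is $O(\eps Y^2)$.

The second term gives the flux $\tilde S_{kj}\av{f_k}_j$, whose $\eps$ part is negligible by (L1) and (L2). Its remainder is the average of $\tilde S_{kj}\delta_jf_k$. Between two neighboring nodes this product vanishes unless $f_k\ne0$ at one of them. Call that node $x$. Then $|\tilde S_{kj}|\le CrY$ by (L1)--(L3). If $x$ is rough, the product is $O(rY/h)=O(\eta Y)$. If $x$ is smooth, then $\chi=1$ at both nodes, and
\[
|\tilde S_{kj}\delta_jf_k|\le C\|\nabla^2\vp\|_\infty Y^2+C_\vp Y\big(r|\delta_js_k|+r|\delta_ja(\rho)|\big).
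\]
Here $r|\delta_js_k|\le Ch|N_{kj}|$, which tends to zero in $L^2$. Also $r|\delta_ja(\rho)|\le C|\zeta_j|$, and $\delta_ja(\rho)$ vanishes unless $\rho\ge K/C$. By \eqref{eq:Gamma} and (L1), $\Gamma_j\ge\rho^{\gamma-1}\zeta_j^2/C$, so
\[
r|\delta_ja(\rho)|\le CK^{(1-\gamma)/2}\Gamma_j^{1/2}.
\]
By \eqref{eq:bounds} the remainder is admissible. This proves \eqref{eq:ren}.

\subsection{The Spatial Differences}

At a rough node, $\delta_j\beta$ and the left side of \eqref{eq:grad} are $O(r^*\eta)$, and the right side of \eqref{eq:grad} is $O(h\eta Y)$. At a smooth node, $\chi=1$ at $x$ and $x+he_j$, and $\delta_j\beta=O(rY)$ by (L1) and (L2). Moreover,
\[
\delta_j(\rho\vp(w))=2R_j\zeta_j\,\vp(w(x))+\rho(x+he_j)\Big(\sum_k\partial_k\vp(w(x))\,\delta_jw_k+O(\alpha^2/h)\Big).
\]
By (L1), $R_j=r(1+O(\varsigma))$ and $\rho(x+he_j)\delta_jw_k=rM_{kj}(1+O(\varsigma))$. So \eqref{eq:grad} holds at smooth nodes with an error $O(hY^2)$. This completes the proof of Proposition \ref{prop:ren}.

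\end{document}
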